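# Coagulation beyond the gel point: uniqueness, hydrodynamic limit and continuity of the transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Smoluchowski's coagulation equation contracts the Hellinger distance whenever its kernel is positive semidefinite. This gives uniqueness for all time, through and after gelation, for every product kernel $r(x)r(y)$, including the classical gelling kernels $(xy)^\omega$. The argument also covers Flory's equation with kernel $x^\alpha y+xy^\alpha$. A related entropy estimate gives a law of large numbers, with a rate, for the Marcus–Lushnikov process after gelation. For general gelling kernels, under size bounds alone, we prove that the mass never jumps. We also prove that, for data with all moments finite, gelation occurs exactly when the second moment blows up. Finally, we construct smooth homogeneous kernels satisfying the same bounds for which uniqueness fails.

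## 1. Introduction

### 1.1. The equations

Let $K:(0,\infty)^2\to[0,\infty)$ be symmetric and Borel, and let $\ell$ be Borel with $0\le\ell(x)\le C(1+x)$. Write

$$\Delta\phi(x,y)=\phi(x+y)-\phi(x)-\phi(y),\qquad K\mu(x)=\int K(x,y)\,\mu(dy),\qquad K(\mu,\nu)=\langle K\mu,\nu\rangle .$$

We study

$$\frac{d}{dt}\langle\phi,\mu_t\rangle=\frac12\iint K\,\Delta\phi\,d\mu_t\,d\mu_t-G(t)\langle\ell\phi,\mu_t\rangle. \tag{1}$$

Here $M(t)=\langle x,\mu_t\rangle$ is the mass, $m=M(0)>0$, and $G(t)=m-M(t)$ is the mass of the gel. The case $\ell=0$ is Smoluchowski's equation. The case $\ell(x)=\lim_{y\to\infty}K(x,y)/y$ is Flory's equation. The gelation time is $T_g=\inf\{t:G(t)>0\}$.

A *solution* is a measurable family $(\mu_t)_{t\ge0}$ of nonnegative measures on $(0,\infty)$ such that:

- $\langle1,\mu_t\rangle\le\langle1,\mu_0\rangle<\infty$ and $M(t)\le m<\infty$;
- $\int_0^t\langle \mathbf 1_{x\le b}K\mu_s,\mu_s\rangle\,ds<\infty$ for all $b,t$;
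- the time-integrated form of (1) holds for all bounded Borel $\phi$ vanishing for large $x$.

For the kernels of Fournier and Laurençot [FL], this agrees with their definition, by a monotone class argument.

### 1.2. Previous results

Gelation is known for broad classes of kernels of homogeneity greater than one [J, EMP, F]. Global existence and subsequential convergence of the Marcus–Lushnikov process are also known [J, N1, FG, FL]. To our knowledge, the best results on the following questions are these.

*Uniqueness after gelation.* This is known for $K=xy$, by Kokholm [K] and Normand–Zambotti [NZ]. For Flory-type equations it is known for eventually multiplicative kernels (Norris [N2]), bilinear kernels (Heydecker–Patterson [HP]) and eventually conservative kernels (Andreis–Iyer–Magnanini [AIM]). All these results use exact bilinear structure, at least outside a bounded set; see also the discussion in [MN]. They do not cover the polymerization kernel $(xy)^\omega$, $\frac12<\omega<1$, of [HEZ], or the kernel $x^\alpha y+xy^\alpha$, $0<\alpha<1$, of [FL]. For these kernels the particle system was not known to have a deterministic limit after gelation. The convergence rates of [CF, BC] concern non-gelling kernels.

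*The transition.* Continuity of $M$ at $T_g$ is described in [FL] as a well-known open problem. Norris [N1] proved uniqueness as long as the second moment stays finite. Equality of this blow-up time with $T_g$ is known for approximately multiplicative and bilinear kernels [N2, HP].

*Non-uniqueness.* Norris [N1] gave an example. Its kernel is discontinuous and is defined through rationally independent masses.

### 1.3. Results

Our structural hypothesis is

$$K(x,y)=P(x,y)+x\,\ell(y)+\ell(x)\,y,\qquad P\ge0\ \text{ positive semidefinite}. \tag{P}$$

Positive semidefinite means that every finite matrix $(P(x_i,x_j))$ is so. No continuity or growth condition is placed on $P$.

For Smoluchowski's equation, (P) says that $K$ is positive semidefinite. Examples are $r(x)r(y)$ for any Borel $r\ge0$, $\min(x,y)^q$ and $(xy)^p(x+y)^{-q}$ for $q\ge 0$, and sums and products of these. Flory's equation for $x^\alpha y+xy^\alpha$, $0<\alpha<1$, is the case $P=0$, $\ell(x)=x^\alpha$.

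Let $h^2(\mu,\nu)=\int(\sqrt{d\mu}-\sqrt{d\nu})^2$ be the squared Hellinger distance.

**Theorem 1 (contraction and uniqueness).** *Assume (P). Let $\mu,\nu$ be solutions, with the same initial mass if $\ell\not\equiv0$. Then for all $t\ge0$,*

$$h^2(\mu_t,\nu_t)+\frac14\int_0^tP(\mu_s-\nu_s,\mu_s-\nu_s)\,ds\le h^2(\mu_0,\nu_0).$$

*In particular, each initial datum has at most one solution on $[0,\infty)$.*

Now start with $N$ particles of mass one, and let each unordered pair with masses $i,j$ merge at rate $K(i,j)/N$. Let $\eta_k(t)$ be the number of particles of mass $k$ in this Marcus–Lushnikov process.

**Theorem 2 (hydrodynamic limit).** *Assume (P), $K(1,k)>0$ for all $k\in\mathbb N$, and $K(k,k)=o(k^2)$. Put $\kappa_N=\max_{k\le N}K(k,k)/k$, so that $\kappa_N=o(N)$. There is a unique solution $\sum_k c_k(t)\delta_k$ starting from $\delta_1$, and for all $N$ and $t$,*

$$\mathbb E\sum_{k\ge1}\Big|\frac{\eta_k(t)}N-c_k(t)\Big|\le 6N^{-1/3}+\sqrt{2t\kappa_N/N}.$$

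For $(xy)^\omega$ with $\frac12<\omega<1$, the error is $O(N^{-1/3}+N^{\omega-1})$ at every fixed time. The condition $o(k^2)$ cannot be relaxed to $O(k^2)$: the kernel $xy$ satisfies (P) with $\ell=0$, but its particle system converges to Flory's equation.

The next result needs no positive definiteness. Let $0<\gamma\le1$, $\lambda=1+\gamma$ and $a,A>0$, and assume

$$K(x,y)\le Ax^\gamma y\ \ (x\le y),\qquad K(x,y)\ge ax^\lambda\ \ (x\le y\le2x),\qquad \ell(x)\le Ax^\gamma. \tag{H}$$

This covers both equations for every kernel comparable to

$$K_{\alpha\beta}(x,y)=x^\alpha y^\beta+x^\beta y^\alpha,\qquad 0<\alpha\le\beta\le1,\quad \lambda=\alpha+\beta>1 .$$

In particular it covers the whole class $(A_\alpha)$ of [FL]. Write $M_{>b}(t)=\langle x\mathbf 1_{x>b},\mu_t\rangle$ and $C_0=8a^{-1}(1-2^{-\gamma/2})^{-2}$.

**Theorem 3 (the transition is continuous and sharp).** *Under (H), every solution has $T_g<\infty$ and the following properties.*

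*(a) $M$ is continuous on $[0,\infty)$.*

*(b) For $t<T_g$ and $b>0$,*

$$M_{>b}(t)\le\frac{2C_0\,b^{-\gamma}}{T_g-t},\qquad \langle x^\lambda,\mu_t\rangle\ge\frac1{A(T_g-t)}.$$

*(c) Suppose all positive moments of $\mu_0$ are finite. Then $T_g>0$ and all positive moments are locally bounded on $[0,T_g)$. Hence $T_g$ is the blow-up time of the second moment. Both $T_g$ and $(\mu_t)_{t\le T_g}$ are determined by $K$ and $\mu_0$.*

Size bounds, smoothness and homogeneity cannot replace (P) in Theorem 1.

**Theorem 4 (non-uniqueness).** *For each $K_{\alpha\beta}$ as above there is a smooth kernel $K$, homogeneous of degree $\lambda$, with $K_{\alpha\beta}\le K\le CK_{\alpha\beta}$, for which the following holds. Equation (1) with $\ell(x)=\lim_{y\to\infty}K(x,y)/y$ has two distinct solutions with the same finite-mass initial datum on $\mathbb N$.*

For $\beta<1$ this is Smoluchowski's equation. For $\beta=1$ it is Flory's equation with a kernel in the class $(A_\alpha)$.

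Two questions remain open here. We do not decide uniqueness after gelation for Smoluchowski's equation with the exact kernel $K_{\alpha\beta}$, $\alpha\ne\beta$. Also, the datum in Theorem 4 has a heavy tail, and we do not know whether it can be taken compactly supported.

**Sources of ideas.** Andreis, König, Langhammer and Patterson [AKLP] observed that a positive semidefinite kernel gives their large-deviation rate function a unique minimizer. Its role here also resembles that of the Lasry–Lions monotonicity condition [LL]. Theorem 2 uses Yau's relative entropy method [Y]. Lemma 7 is a variant of the tail estimates of [J, EMP, FL]. The strategy for Theorem 3(a) is adapted from Riordan and Warnke's work on Achlioptas processes [RW]. The alternating mechanism in Theorem 4 is that of Norris [N1].

## 2. Preliminaries

For $\phi=\mathbf 1_{(0,b]}$ we have $\Delta\phi(x,y)\le-\mathbf 1_{x\le b}$. Inserting this in (1) and letting $b\to\infty$ gives

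$$\int_0^\infty K(\mu_t,\mu_t)\,dt\le2\langle1,\mu_0\rangle. \tag{2}$$

Thus (1) extends to all bounded Borel $\phi$. Equivalently,

$$\mu_t=\mu_0+\int_0^t(Q_s-L_s\mu_s)\,ds,\qquad L_s=K\mu_s+G(s)\ell, \tag{3}$$

where $Q_s$ is the image of $\frac12K\,\mu_s\otimes\mu_s$ under addition. Gelation carries mass to infinity, but the balance law for the *number* of particles holds at all times. The proof of Theorem 1 uses only this law, which is why it passes through gelation.

By (3), $\mu_t$ is absolutely continuous in total variation. We may therefore use test functions that are $C^1$ in time for the supremum norm. Differential inequalities below are understood in integrated form.

If $\phi\ge0$ is bounded and subadditive, then $\langle\phi,\mu_t\rangle$ is continuous and nonincreasing. Hence $M=\sup_b\langle x\wedge b,\mu_t\rangle$ is nonincreasing and lower semicontinuous, so it is right-continuous. Taking $\phi=x\mathbf 1_{x\le b}$ shows that $G+M_{>b}$ is continuous and nondecreasing.

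**Lemma 5.** *Let $P\ge0$ be Borel and positive semidefinite. Let $\mu,\nu$ be finite nonnegative measures with $P(\mu,\mu),P(\nu,\nu)<\infty$. Then $2P(\mu,\nu)\le P(\mu,\mu)+P(\nu,\nu)$, and $P(\sigma,\sigma)\ge0$ for every signed measure with $|\sigma|\le\mu+\nu$.*

*Proof.* Let $E_n=\{x:P(x,x)\le n\}$, so that $P\le n$ on $E_n^2$. Let $\sigma=s|\sigma|$ be a nonzero finite signed measure on $E_n$, and sample $X_1,\dots,X_k$ independently from the normalization of $|\sigma|$. Take expectations in
$$k^{-2}\sum_{i,j}s(X_i)s(X_j)P(X_i,X_j)\ge0$$
and let $k\to\infty$. This gives $P(\sigma,\sigma)\ge0$. Applying it to $(\mu-\nu)\mathbf 1_{E_n}$ and using monotone convergence proves the first claim. The second follows by dominated convergence. ∎

We also need a standard existence and compactness statement.

**Lemma 6.** *Suppose $K(j,k)/k\to\ell(j)$ as $k\to\infty$, for each $j\in\mathbb N$. Every $\mu_0$ on $\mathbb N$ with finite mass has a solution carried by $\mathbb N$. If $\mu^n$ are such solutions and $\langle x,|\mu^n_0-\mu_0|\rangle\to0$, then a subsequence converges at each site, locally uniformly in time, to a solution starting from $\mu_0$.*

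*Proof.* The equation reads $\dot c_j=\frac12\sum_{i<j}K(i,j-i)c_ic_{j-i}-L_jc_j$, where

$$L_j=m\ell(j)+\sum_k\Big(\frac{K(j,k)}k-\ell(j)\Big)kc_k .$$

On sets of bounded mass, $L_j$ is bounded and is continuous under coordinatewise convergence. The Arzelà–Ascoli theorem gives the second assertion.

For existence, keep the equations with $j\le n$ and set $c_j=0$ for $j>n$, leaving $m$ unchanged. This finite system preserves $c\ge0$ and $\sum_k kc_k\le m$, and $\sum_kc_k$ is nonincreasing. The same compactness argument applies as $n\to\infty$. ∎

## 3. Proof of Theorem 1

Under (P), since $M+G=m$, every solution satisfies

$$L_t(x)=P\mu_t(x)+x\langle\ell,\mu_t\rangle+m\ell(x),\qquad \frac d{dt}\langle1,\mu_t\rangle=-\frac12P(\mu_t,\mu_t)-m\langle\ell,\mu_t\rangle. \tag{4}$$

Let $g_t=\sqrt{\mu_t\nu_t}$ be the geometric mean of the two measures. We first prove

$$\langle1,g_t\rangle-\langle1,g_0\rangle\ge\frac12\int_0^t\Big(K(g_s,g_s)-\langle L^\mu_s+L^\nu_s,g_s\rangle\Big)ds. \tag{5}$$

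By (2), (4) and Lemma 5, both $K(\mu_s+\nu_s,\mu_s+\nu_s)$ and $\langle L^\mu_s+L^\nu_s,\mu_s+\nu_s\rangle$ are locally integrable in time. So all terms in (5) are finite.

**Densities.** The measure $\rho_0=\mu_0+\nu_0+\int_0^\infty(Q^\mu_s+Q_s^\nu)\,ds$ is finite, and $\mu_t,\nu_t\le\rho_0$. Hence $\mu_t,\nu_t,Q_t^\mu,Q_t^\nu$ have jointly measurable densities $u_t,v_t,q_t^\mu,q_t^\nu$ with respect to $\rho=\rho_0+\rho_0*\rho_0$. By (3), we can choose $u,v$ finite and nonnegative so that, for $\rho$-almost every $x$, they are absolutely continuous in time with

$$\dot u=q^\mu-L^\mu u,\qquad \dot v=q^\nu-L^\nu v .$$

For $\varepsilon>0$ put $\theta=\sqrt{(v+\varepsilon)/(u+\varepsilon)}$. Then

$$\partial_t\sqrt{(u+\varepsilon)(v+\varepsilon)}=\tfrac12\big(\theta q^\mu+\theta^{-1}q^\nu\big)-\tfrac12\big(L^\mu\theta u+L^\nu\theta^{-1}v\big).$$

**Gain term.** By the arithmetic–geometric mean inequality, the $\rho$-integral of the first term on the right is

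$$\frac14\iint K(x,y)\Big[\theta(x+y)u(x)u(y)+\frac{v(x)v(y)}{\theta(x+y)}\Big]\rho(dx)\rho(dy)\ \ge\ \frac12K(g,g).$$

**Loss term.** As $\varepsilon\to0$, both $\theta u$ and $\theta^{-1}v$ tend to $\sqrt{uv}$. Both are at most $u+v$, because $\theta$ lies between $1$ and $\sqrt{v/u}$. Integrating in $(s,x)$ and using dominated convergence proves (5).

**Conclusion.** Put $\bar\mu=(\mu+\nu)/2$, $\delta=\mu-\nu$ and $e=\bar\mu-g$. Then $e\ge0$ and $\langle1,e\rangle=\frac12h^2(\mu,\nu)$. By (4) and (5),

$$\frac d{dt}\langle1,\bar\mu\rangle=-\frac12P(\bar\mu,\bar\mu)-\frac18P(\delta,\delta)-m\langle\ell,\bar\mu\rangle,$$

$$\frac d{dt}\langle1,g\rangle\ge\frac12P(g,g)-P(g,\bar\mu)-\langle x,g\rangle\langle\ell,e\rangle-m\langle\ell,g\rangle .$$

Subtracting gives

$$\frac d{dt}\langle1,e\rangle\le-\frac12P(e,e)-\frac18P(\delta,\delta)-\big(m-\langle x,g\rangle\big)\langle\ell,e\rangle .$$

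Both quadratic forms are nonnegative by Lemma 5. The last term vanishes if $\ell=0$. Otherwise it is nonpositive, since $\langle x,g\rangle\le\langle x,\bar\mu\rangle\le m$. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

The hypothesis gives $\ell(k)=o(k)$ and $P(j,k)\le\sqrt{P(j,j)P(k,k)}=o(k)$. So Lemma 6 gives existence, and Theorem 1 gives uniqueness.

Write $\dot c_k=q_k-L_kc_k$. Each $L_k$ is bounded and $K(1,k-1)>0$. By induction, $c_k(t)>0$ for $t>0$, and $c_k(t)\ge a_kt^{k-1}$ on $[0,1]$ for some $a_k>0$.

Let $p_t$ be the law of $\eta(t)$ on the finite set $\{\sum_k k\eta_k=N\}$. It is strictly positive for $t>0$. We compare it with the Poisson law

$$\pi_t(\eta)=\prod_{k\ge1}e^{-Nc_k(t)}\frac{(Nc_k(t))^{\eta_k}}{\eta_k!},\qquad H(t)=\sum_\eta p_t(\eta)\log\frac{p_t(\eta)}{\pi_t(\eta)} .$$

Away from the initial state, $p_t(\eta)=O(t)$ and $\log\pi_t(\eta)=O(|\log t|)$ as $t\to0$. Thus $H$ is continuous at $0$, and

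$$H(0)=\log(N!\,e^NN^{-N})\le1+\tfrac12\log N .$$

**Entropy production.** Let $r(\eta,\eta')$ be the jump rates, $r(\eta)$ the total rate, and $f=p_t/\pi_t$. The forward equation gives

$$\dot H=\sum_\eta p_t(\eta)\Big[\sum_{\eta'}r(\eta,\eta')\log\frac{f(\eta')}{f(\eta)}-\partial_t\log\pi_t(\eta)\Big].$$

Using $\log z\le z-1$ and exchanging $\eta$ and $\eta'$, we get

$$\dot H\le\sum_\eta p_t(\eta)\Big[\sum_{\eta'}\frac{\pi_t(\eta')r(\eta',\eta)}{\pi_t(\eta)}-r(\eta)-\partial_t\log\pi_t(\eta)\Big]. \tag{6}$$

Suppose $\eta$ arises from $\eta'$ by merging masses $i$ and $j$. The corresponding term of the inner sum is $K(i,j)c_ic_j\eta_{i+j}/c_{i+j}$, multiplied by $\frac12$ if $i=j$. So the inner sum equals $\sum_k\eta_kq_k/c_k$. With $\xi=\eta/N$, the other two terms are

$$r(\eta)=\frac N2K(\xi,\xi)-\frac12\sum_kK(k,k)\xi_k,\qquad \partial_t\log\pi_t(\eta)=\sum_k\eta_k\Big(\frac{q_k}{c_k}-L_k\Big)-N\frac d{dt}\sum_kc_k .$$

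Now use (4) and $\langle x,\xi\rangle=m=1$. The terms $\langle\ell,c\rangle$ and $\langle\ell,\xi\rangle$ cancel, and the bracket in (6) equals

$$-\frac N2P(\xi-c,\xi-c)+\frac12\sum_kK(k,k)\xi_k\ \le\ \frac{\kappa_N}2 .$$

Therefore

$$H(t)\le1+\tfrac12\log N+\tfrac12t\kappa_N. \tag{7}$$

**From entropy to distance.** Let $\Sigma=\sum_{k\le n}|\eta_k-Nc_k|$. Since $\sum_kc_k\le1$, the Poisson moment generating function gives $\mathbb E_{\pi_t}e^{\theta \Sigma}\le2^ne^{N\theta^2}$ for $0<\theta\le1$. The entropy inequality then gives $\theta\,\mathbb E\Sigma\le H+n+N\theta^2$. Hence

$$\mathbb E\Sigma/N\le2\sqrt{(H+n)/N}.$$

Indeed, take $\theta=\sqrt{(H+n)/N}$ if this is at most $1$, and otherwise use $\Sigma\le2N$.

The sites $k>n$ contribute at most $2/n$, by the mass bounds. Take $n=\lceil N^{1/3}\rceil$, so that $1+\frac12\log N+n\le4N^{1/3}$. Then (7) gives the stated estimate. ∎

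## 5. Proof of Theorem 3

Under (H) we have $K\le A(1+x)(1+y)$. If $x\psi(x)$ is bounded, symmetry turns (1) into

$$\frac d{dt}\langle x\psi,\mu_t\rangle=\iint xK(x,y)\big(\psi(x+y)-\psi(x)\big)\,d\mu_t\,d\mu_t-G\langle x\ell\psi,\mu_t\rangle. \tag{8}$$

### 5.1. Three estimates

**Lemma 7.** *For all $b,t>0$, $\ \int_0^tM_{>b}(s)^2\,ds\le C_0b^{-\gamma}\big(G(t)+M_{>b}(t)\big)$.*

*Proof.* Let $z\ge b$ and $\phi=x\wedge z$. Then $\Delta\phi\le0$ everywhere. On $(z,2z]^2$ we have $\Delta\phi=-z$ and $K\ge az^\lambda$. Therefore

$$\frac a8z^\gamma\int_0^t\langle x\mathbf 1_{z<x\le2z},\mu_s\rangle^2ds\le m-\langle\phi,\mu_t\rangle\le G(t)+M_{>b}(t).$$

Sum the $L^2(0,t)$ norms over $z=2^jb$, $j\ge0$. ∎

Before $T_g$, the function $M_{>b}$ is nondecreasing. Choosing $b$ with $M_{>b}(0)>0$ in Lemma 7 shows that $T_g<\infty$.

The next monotonicity formula limits how quickly large particles can disappear.

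**Lemma 8.** *Let $r,t_1>0$, and define $p(t)>0$ on $[0,t_1)$ by $p(t)^\gamma=2Am\gamma(t_1-t)$. Then*

$$t\mapsto p(t)^{-1}\big\langle xe^{-p(t)x}\mathbf 1_{x>r},\mu_t\big\rangle$$

*is nondecreasing.*

*Proof.* For $\psi=e^{-px}\mathbf 1_{x>r}$ we have $\psi(x+y)-\psi(x)\ge-\psi(x)(1-e^{-py})$. We use three bounds:
$$K\le A(x^\gamma y+xy^\gamma),\qquad 1-e^{-py}\le\min\{1,(py)^{1-\gamma}\},\qquad (px)^\gamma\le1+px.$$
They give

$$\int K(x,y)(1-e^{-py})\,\mu_t(dy)+G\ell(x)\le Am(x^\gamma+p^{1-\gamma}x)\le2Am\,p^{-\gamma}(1+px).$$

Since $\dot p=-2Am\,p^{1-\gamma}$, the right side equals $-\dot p/p-\dot px$. The term $\dot px$ is cancelled by $\partial_t\psi=-\dot px\psi$. So (8) shows that $F=\langle x\psi,\mu_t\rangle$ satisfies $\dot F\ge(\dot p/p)F$. ∎

**Lemma 9.** *Assume only the upper bounds in (H). For $z>0$ put*

$$D_z(t)=\langle x^\lambda\mathbf 1_{x<z},\mu_t\rangle,\qquad U_z(t)=G(t)+\langle x\min(1,x/z),\mu_t\rangle .$$

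*If $t\ge s$ and $\vartheta:=1-AD_z(s)(t-s)>0$, then $D_z(t)\le D_z(s)/\vartheta$ and $U_z(t)\le U_z(s)/\vartheta^2$.*

*Proof.* For $x\le y$ we have $(x+y)^\lambda-x^\lambda-y^\lambda\le2xy^\gamma$. Hence $\dot D_z\le AD_z^2$.

Let $\psi=\min(1,x/z)$, so that $U_z=m-\langle x(1-\psi),\mu_t\rangle$. By (8),

$$\dot U_z=\iint xK(x,y)\big(\psi(x+y)-\psi(x)\big)\,d\mu_t\,d\mu_t+G\langle x\ell(1-\psi),\mu_t\rangle.$$

The first integrand vanishes unless $x<z$. It is at most $Ax^\lambda y\psi(y)$ if $y\ge x$, and at most $Ay^\lambda x\psi(x)$ if $y<x$. The last term is at most $AGD_z$. Thus $\dot U_z\le2AD_zU_z$. Integrating the two differential inequalities proves the lemma. ∎

### 5.2. Proof of (a)

We already know that $M$ is right-continuous. Suppose that $\delta=M(T-)-M(T)>0$ for some $T>0$.

Fix $r>0$. Since $G+M_{>r}$ is continuous, we have $M_{>r}\ge2\delta/3$ on $[T-\tau,T)$ for some small $\tau>0$. Define $b$ by

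$$C_0m\,b^{-\gamma}=\tau\delta^2/16 .$$

By Lemma 7, there is $s\in[T-\tau,T)$ with $M_{>b}(s)\le\delta/3$. At time $s$, the interval $(r,b]$ therefore carries mass at least $\delta/3$.

Apply Lemma 8 with $t_1=T+\tau$. We have $p(T)/p(s)\ge2^{-1/\gamma}$ and $(p(s)b)^\gamma\le64AC_0m^2/\delta^2$. Consequently

$$M_{>r}(T)\ge2^{-1/\gamma}\,\frac\delta3\,\exp\Big(-\big(64AC_0m^2/\delta^2\big)^{1/\gamma}\Big).$$

The right side does not depend on $r$, while the left side tends to zero as $r\to\infty$. This contradiction proves (a).

### 5.3. Proof of (b)

Put $\zeta=C_0b^{-\gamma}$ and $I(t)=\int_0^tM_{>b}^2\,ds$. On $[0,T_g)$, Lemma 7 reads $I\le\zeta M_{>b}$, so $\dot I\ge I^2/\zeta^2$. Since $I$ stays finite, $I(t)\le\zeta^2/(T_g-t)$. By monotonicity of $M_{>b}$,

$$\frac{T_g-t}2\,M_{>b}(t)^2\le I\Big(\frac{T_g+t}2\Big)\le\frac{2\zeta^2}{T_g-t}.$$

This is the first bound.

Now suppose $G(s)=0$ and $\langle x^\lambda,\mu_s\rangle<\infty$. Then $U_z(s)\to0$ as $z\to\infty$. Since $G\le U_z$, Lemma 9 shows that

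$$T_g\ge s+\frac1{A\langle x^\lambda,\mu_s\rangle}.$$

This gives the second bound. Taking $s=0$ also gives $T_g>0$ in (c).

### 5.4. Proof of (c)

Fix $T<T_g$. By (b), there is $\Lambda$ such that $M_{>b}(t)\le\Lambda b^{-\gamma}$ for all $t\le T$ and $b>0$. Hence, for $z\ge1$,

$$\langle x^\lambda\mathbf 1_{x\le z},\mu_t\rangle\le m+\int_1^z\gamma b^{\gamma-1}M_{>b}(t)\,db\le m+\Lambda\log z. \tag{9}$$

We absorb this logarithm by letting the order of the moment decrease in time. Put

$$w(x)=1+\min(x,n),\qquad q(t)=q_0e^{-5A\Lambda t},\qquad \psi=w^{q(t)},\qquad Z=\langle x\psi,\mu_t\rangle,$$

where $q_0$ is large enough that $q(T)\ge1$. Mass is conserved on $[0,T]$ and $x(\psi(x)-\psi(n))$ is bounded. So (8) gives

$$\dot Z=\dot q\,\langle x\psi\log w,\mu_t\rangle+\iint_{x<n}xK(x,y)\big(\psi(x+y)-\psi(x)\big)\,d\mu_t\,d\mu_t .$$

Split the integral into three regions.

* If $y\le x/q$, then $\psi(x+y)-\psi(x)\le2q\psi(x)y/x$ and $y\le w(x)$. By (9), this region contributes at most $2Aq\langle x\psi\,(m+\Lambda\log w),\mu_t\rangle$.
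* If $y\ge qx$, then $\psi(x+y)\le3\psi(y)$ and $x\le w(y)$. By (9), this region contributes at most $3A\langle x\psi\,(m+\Lambda\log w),\mu_t\rangle$.
* If $x/q<y<qx$, then $\psi(x+y)\le(1+q)^q\psi(x)$ and $K\le Aq\,x^\gamma y$. Since $M_{>x/q}\le\Lambda qx^{-\gamma}$, this region contributes at most $A\Lambda q^2(1+q)^qZ$.

The logarithmic terms are absorbed by $\dot q=-5A\Lambda q$. Thus $\dot Z\le CZ$ on $[0,T]$, with $C$ independent of $n$. Apply Gronwall's lemma and let $n\to\infty$. Since $q(T)$ can be made arbitrarily large, all positive moments are bounded on $[0,T]$.

Finally, consider two solutions with the same $K$ and $\mu_0$, possibly with different $\ell$, and with gelation times $T_g\le T_g'$. On $[0,T_g)$ both solve Smoluchowski's equation. We use Norris's theorem [N1, Theorem 2.1]: if $K\le C(1+x)(1+y)$ and $\langle(1+x)^2,\mu_t\rangle$ is locally integrable in time, then any other solution with the same datum agrees with $\mu$.

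So the two solutions agree on $[0,T_g)$, and at $T_g$ by continuity in total variation. By (b), their common $\lambda$-th moment diverges at $T_g$. This forces $T_g'=T_g$. ∎

### 5.5. The giant particle

For the model kernel of [FL], we can now remove from their theorem both the subsequence and the excluded neighbourhood of $T_g$.

**Corollary 10.** *Let $K=x^\alpha y+xy^\alpha$ with $0<\alpha<1$. Consider Marcus–Lushnikov processes of total mass $m_n$ whose normalized initial states converge to a measure $\mu_0$ of mass one, as in assumption (I) of [FL]. The whole sequence converges in probability to the unique solution of Flory's equation. The mass $X_n(t)$ of the largest particle satisfies*

$$\sup_{t\ge0}\big|X_n(t)/m_n-G(t)\big|\longrightarrow0\quad\text{in probability.}$$

*Proof.* By [FL, Propositions 2.3–2.4 and Theorem 2.5], the sequence is tight, and every limit solves Flory's equation and has $G(\infty)=1$. Along a convergent subsequence, $X_n/m_n\to G$ in probability, uniformly outside any neighbourhood of $T_g$.

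By Theorem 1 the limit is unique and deterministic, so the whole sequence converges. The functions $X_n$ are nondecreasing, and $G$ is continuous by Theorem 3(a). Hence the convergence is also uniform near $T_g$. ∎

## 6. Proof of Theorem 4

We place particles at the sizes $R^n$ and arrange that each level rapidly absorbs the level below it. If level $n+2$ survives, it removes level $n+1$, and so level $n$ survives. Either the even levels or the odd levels can then survive.

### 6.1. The kernel

Let $R$ be a large integer, let $\gamma=\lambda-1$, and put

$$J=(\log R)^2,\quad B=(\log R)^3,\quad Y=\frac R{4B^2},\quad S=\frac{R^\gamma}2,\quad T=JR^\gamma,\quad\varepsilon=e^{-R}.$$

Choose a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $[2Y,RB]$ and supported in $[Y,2RB]$. Define the symmetric kernels

$$W(x,y)=Rx^\lambda\chi(y/x)\quad(x\le y),\qquad K=\varepsilon K_{\alpha\beta}+W .$$

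The kernel $K/\varepsilon$ is smooth and homogeneous and obeys the bounds of Theorem 4. Dividing by $\varepsilon$ only rescales time, so we work with $K$.

For $x\le y$ we have $K_{\alpha\beta}\le2x^\gamma y$ and $W\le4B^2x^\gamma y$. Also $\ell\le2\varepsilon x^\gamma$. So Lemma 9 applies with $A=5B^2$.

### 6.2. The induction step

**Proposition 11.** *For $R$ sufficiently large the following holds for all integers $n,N\ge0$. Let $\mu$ be a solution with*

$$\mu_0=\sum_{j=-n}^N(2R)^{-j}\delta_{R^j}.$$

*Suppose that either $N=0$, or $\mu_t([R^2,BR^2])\ge\frac12(2R)^{-2}$ for $t\le T/S^2$. Then $\mu_t([1,B])\ge\frac12$ for $t\le T$.*

*Proof.* All estimates are as $R\to\infty$, uniformly in $n$, $N$, the solution and $t\le T$.

**Step 1: rough bounds.** We have $D_{1/R}(0)\le\sum_{j\le-2}S^j=O(R^{-2\gamma})$ and $U_{1/R}(0)\le5$. Since $ATR^{-2\gamma}\to0$, Lemma 9 gives

$$D_{1/R}=O(R^{-2\gamma}),\qquad G+\langle x\mathbf 1_{x\ge1/R},\mu_t\rangle\le20,\qquad D_R=O(R). \tag{10}$$

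In particular $\mu_t([1,\infty))\le20$.

**Step 2: particles smaller than $1$.** For $r\in\{1,R\}$ put

$$y_r=rY/R,\qquad \phi_r(x)=\min(x,y_r)^4\,\mathbf 1_{x<r},\qquad F_r=\langle\phi_r,\mu_t\rangle .$$

For $x\le y$,

$$\Delta\phi_r(x,y)\le15xy^3\,\mathbf 1_{y<y_r}-y_r^4\,\mathbf 1_{y<r\le x+y}. \tag{11}$$

Consider the first term on the right. Its contribution to $\dot F_r$ through $\varepsilon K_{\alpha\beta}$ is at most $30\varepsilon R^3D_R^2=O(\varepsilon R^5)$. Through $W$, it contributes only when $x\le y/Y<r/R$.

For $r=1$ this gives $\dot F_1\le15AD_{1/R}F_1+O(\varepsilon R^5)$. Since $F_1(0)=O(R^{-3})$, we obtain $F_1=O(R^{-3})$. For large $R$ we have $x^{\lambda+1}\le R^{3-\lambda}\phi_1(x)$ on $[1/R,1)$. Hence

$$V:=\langle x^{\lambda+1}\mathbf 1_{x<1},\mu_t\rangle\le R^{-1}D_{1/R}+R^{3-\lambda}F_1=O(R^{-\lambda}). \tag{12}$$

**Step 3: few small particles grow to size $Y$.** Let

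$$f(t)=\frac12\iint K\,\mathbf 1_{\max(x,y)<R\le x+y}\,d\mu_t\,d\mu_t,\qquad \Psi=1+F_R+Y^4\int_0^tf\,ds.$$

By (11),

$$\dot\Psi\le15RV\langle y^3\mathbf 1_{y<Y},\mu_t\rangle+O(\varepsilon R^5).$$

Splitting at $y=1$ and using Hölder's inequality gives $\langle y^3\mathbf 1_{y<Y},\mu_t\rangle\le V+20^{1/4}F_R^{3/4}$. Thus $\dot\Psi\le CR^{-\gamma}\Psi^{3/4}$. As $\Psi(0)=O(1)$, we get $\Psi=O(J^4)$. Therefore

$$\mu_t([Y,R))+\int_0^tf\,ds\le\Psi/Y^4=O(R^{-7/2}). \tag{13}$$

**Step 4: the level at size $R$ is removed.** Let $\phi$ be the indicator of $[R,2RB^2]$, and let $v(t)=\langle\phi,\mu_t\rangle$. For $x\le y$ we have $\Delta\phi\le\mathbf 1_{x+y\ge R}$ if $y<R$, and $\Delta\phi\le-\phi(x)$ if $y\ge R$. Also $W\ge R^{1+\lambda}$ on $[R,2RB^2]\times[R^2,BR^2]$. Hence

$$\dot v\le f-R^{1+\lambda}\mu_t([R^2,BR^2])\,v .$$

If $N=0$, then $v(0)=0$. Otherwise $v(0)=1/(2R)$, and the damping rate is at least $R^\gamma/8$ until time $T/S^2=4JR^{-\gamma}$. In both cases

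$$v(t)\le R^{-1}\big(e^{-R^\gamma t/8}+e^{-J/2}\big)+\int_0^tf\,ds .$$

Together with (13), this gives

$$\int_0^T\mu_t([Y,2RB^2])\,dt=O(R^{-\lambda}). \tag{14}$$

**Step 5: the level at size $1$ survives.** Now let $\phi(x)=(1-x/B)_+\mathbf 1_{x\ge1}$. For $x\le y$,

$$\Delta\phi(x,y)\ge-\frac xB\,\mathbf 1_{x<1\le y\le B}-2\cdot\mathbf 1_{1\le x\le B}.$$

If $1\le x\le B$, $y\ge x$ and $W(x,y)>0$, then $y\in[Y,2RB^2]$. By (10), the losses through $\varepsilon K_{\alpha\beta}$ and through the gel occur at rate $O(\varepsilon R)$. Hence

$$\frac d{dt}\langle\phi,\mu_t\rangle\ge-\frac{20RV}B-40RB^\lambda\mu_t([Y,2RB^2])-O(\varepsilon R).$$

By (12) and (14), the total loss up to time $T$ is $O(J/B+B^\lambda R^{-\gamma}+\varepsilon RT)=o(1)$. Since $\langle\phi,\mu_0\rangle=1-1/B$, we conclude that $\mu_t([1,B])\ge1-o(1)$. ∎

### 6.3. Two solutions

Fix $R$ large enough for Proposition 11. By Lemma 6, there is a solution $\mu^N$ on $\mathbb N$ starting from $\sum_{n=0}^N(2R)^{-n}\delta_{R^n}$. Consider the properties

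$$\mathcal A_n:\qquad\mu_t([R^n,BR^n])\ge\tfrac12(2R)^{-n}\quad\text{for all }t\le TS^{-n}.$$

Since $K$ and $\ell$ are homogeneous of degrees $\lambda$ and $\gamma$, equation (1) is invariant under the rescaling

$$\tilde\mu_t(E)=(2R)^n\mu_{tS^{-n}}(R^nE).$$

Apply Proposition 11 to these rescalings. It shows that $\mu^N$ satisfies $\mathcal A_N$, and that $\mathcal A_{n+2}$ implies $\mathcal A_n$ for $0\le n\le N-2$. So $\mu^N$ satisfies $\mathcal A_0$ for even $N$ and $\mathcal A_1$ for odd $N$.

By Lemma 6, we can pass to the limit along even and odd subsequences. This gives two solutions starting from $\sum_{n\ge0}(2R)^{-n}\delta_{R^n}$, which has mass $2$. Each property involves only finitely many sites, so one limit satisfies $\mathcal A_0$ and the other satisfies $\mathcal A_1$.

These two properties are incompatible. Indeed, $W\ge R$ on $[1,B]\times[R,BR]$. For a solution on $\mathbb N$ satisfying $\mathcal A_1$, testing with $\mathbf 1_{x\le B}$ gives

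$$\mu_t([1,B])\le e^{-t/4}\qquad\text{for } t\le T/S=2J .$$

At $t=2J\le T$ this contradicts $\mathcal A_0$. The two solutions are therefore distinct. ∎

## References

[AIM] L. Andreis, T. Iyer, E. Magnanini, *Convergence of cluster coagulation dynamics*, arXiv:2406.12401.

[AKLP] L. Andreis, W. König, H. Langhammer, R. I. A. Patterson, *Spatial particle processes with coagulation: Gibbs-measure approach, gelation and Smoluchowski equation*, arXiv:2401.06668.

[BC] S. Baudelet, R. Catellier, *Convergence rate of observables in the Marcus–Lushnikov process toward Smoluchowski with singular homogeneous kernels*, arXiv:2611.18380.

[CF] E. Cepeda, N. Fournier, *Smoluchowski's equation: rate of convergence of the Marcus–Lushnikov process*, Stochastic Process. Appl. 121 (2011).

[EMP] M. Escobedo, S. Mischler, B. Perthame, *Gelation in coagulation and fragmentation models*, Comm. Math. Phys. 231 (2002).

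[F] N. Fournier, *On gelation for the Smoluchowski equation*, arXiv:2501.03867.

[FG] N. Fournier, J.-S. Giet, *Convergence of the Marcus–Lushnikov process*, Methodol. Comput. Appl. Probab. 6 (2004).

[FL] N. Fournier, Ph. Laurençot, *Marcus–Lushnikov processes, Smoluchowski's and Flory's models*, arXiv:0706.2057.

[HEZ] E. M. Hendriks, M. H. Ernst, R. M. Ziff, *Coagulation equations with gelation*, J. Stat. Phys. 31 (1983).

[HP] D. Heydecker, R. I. A. Patterson, *Bilinear coagulation equations*, arXiv:1902.07686.

[J] I. Jeon, *Existence of gelling solutions for coagulation-fragmentation equations*, Comm. Math. Phys. 194 (1998).

[K] N. J. Kokholm, *On Smoluchowski's coagulation equation*, J. Phys. A 21 (1988).

[LL] J.-M. Lasry, P.-L. Lions, *Mean field games*, Jpn. J. Math. 2 (2007).

[MN] M. Merle, R. Normand, *Self-organized criticality in a discrete model for Smoluchowski's equation*, arXiv:1410.8338.

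[N1] J. R. Norris, *Smoluchowski's coagulation equation: uniqueness, nonuniqueness and a hydrodynamic limit for the stochastic coalescent*, Ann. Appl. Probab. 9 (1999), 78–109.

[N2] J. R. Norris, *Cluster coagulation*, Comm. Math. Phys. 209 (2000), 407–435.

[NZ] R. Normand, L. Zambotti, *Uniqueness of post-gelation solutions of a class of coagulation equations*, Ann. Inst. H. Poincaré Anal. Non Linéaire 28 (2011), 189–215.

[RW] O. Riordan, L. Warnke, *Achlioptas process phase transitions are continuous*, Ann. Appl. Probab. 22 (2012).

[Y] H.-T. Yau, *Relative entropy and hydrodynamics of Ginzburg–Landau models*, Lett. Math. Phys. 22 (1991).
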